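# The invariance principle implies planar duality and SLE₈ for spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider planar networks on which random walk converges to Brownian motion modulo time change. We assume nothing else about their degrees, conductances or local geometry. We prove that the walk on the dual networks also converges to Brownian motion, which answers a question of Bertacco, Gwynne and Sheffield. We then prove that the Peano curve of the random spanning tree converges to chordal SLE₈, with no smoothness assumption on the domain. In particular, this holds on almost every supercritical percolation cluster in $\mathbb Z^2$.

## 1. Introduction

### 1.1 Results

A *planar network* is a finite connected graph $G$ drawn without crossings on the Riemann sphere, with conductances $c_e\in(0,\infty)$. Loops and multiple edges are allowed. Infinite locally finite graphs are covered by taking large finite pieces. The dual $G^*$ has a vertex in each face and an edge $e^*$ crossing each edge $e$ once, with $c_{e^*}=1/c_e$.

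Walks are drawn along edges. Curves are compared in the uniform metric modulo increasing reparametrization.

Fix a domain $U\subset\mathbb C$ and planar networks $G_n$. Our only hypothesis is the following.

> **(IP)** There are vertices $o_n\to o\in U$ with this property. For every smooth domain $O\Subset U$ containing $o$, the walk on $G_n$ from $o_n$, stopped on leaving $O$, converges in law to Brownian motion from $o$ stopped on leaving $O$.

**Theorem 1.** *Assume (IP).*

*(a) The duals $G_n^*$ satisfy (IP), from every convergent sequence of starting points in $U$.*

*(b) There are constants $\sigma_n>0$ with the following property. Let $u_n$ be discrete harmonic in a simply connected domain $O\subset U$, and let $u_n\to u$ locally uniformly. Define $v_n$ on dual vertices by*
$$dv_n(e^*)=\sigma_n^{-1}c_e\,du_n(e),\tag{1}$$
*where $e^*$ crosses $e$ from right to left. Then, up to additive constants, $v_n$ converges locally uniformly to the harmonic conjugate of $u$.*

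In each corner of each face, draw an arc from the vertex to the dual vertex. Call it a *rung*, and mark one of its interior points. A *Dobrushin domain* is a Jordan domain $D$ whose boundary consists, in order, of a rung $a$, a primal path $\alpha$, a rung $b$ and a dual path $\beta$. Let $G_D$ and $G_D^*$ be the primal and dual graphs formed by the vertices and edges contained in $\overline D$.

Sample a spanning tree $T$ of $G_D$ containing $\alpha$, with probability proportional to $\prod_{e\in T}c_e$. The duals of the unused edges, together with $\beta$, form the analogous random tree $T^*$ of $G_D^*$. The two trees and the rungs cut $D$ into a chain of triangles, separated by the rungs $r_0=a,r_1,\dots,r_N=b$. The *Peano curve* $\gamma$ joins the marks of successive rungs through these triangles.

For a compact set $U_0\subset U$ and $c>0$, let $\mathcal D_n(U_0,c)$ be the set of pairs $(D,\Phi)$ such that:

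- $D\subset U_0$ is a Dobrushin domain of $G_n$;
- $\Phi:\mathbb H\to D$ is conformal and sends $0,\infty$ to the marks of $a,b$;
- $|\Phi'(i)|\ge c$.

**Theorem 2.** *Assume (IP), and let $(D_n,\Phi_n)\in\mathcal D_n(U_0,c)$ have Peano curves $\gamma_n$. Then $\Phi_n^{-1}(\gamma_n)$ converges in law to chordal SLE₈, as a curve in $\overline{\mathbb H}\cup\{\infty\}$ with the spherical metric.*

*In particular, suppose that $\partial D_n$ converges as a curve to the boundary of an arbitrary Jordan domain $D\Subset U$, and that the two marks converge to distinct points. Then $\gamma_n$ converges in law to SLE₈ in $D$ between these points.*

The second assertion follows from the first by Radó's theorem [P, Theorem 2.11], which lets us choose $\Phi_n$ converging uniformly.

**Corollary 3.** *Put i.i.d. conductances in $[0,\infty)$ on $\mathbb Z^2$, with $\mathbb P(c_e>0)>1/2$. For almost every environment, Theorems 1 and 2 hold for the infinite cluster scaled by $1/n$. This includes the uniform spanning tree of the bond percolation cluster for every $p>1/2$.*

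Indeed, (IP) holds almost surely by the quenched invariance principles of [BB, ABDH].

### 1.2 Previous results

**The Peano curve.** Lawler, Schramm and Werner [LSW] proved convergence to SLE₈ for lattice approximations of $C^1$ domains. The multi-curve extension of Liu, Peltola and Wu [LPW] also assumes a $C^1$ boundary, on the square lattice.

Under an invariance principle alone, convergence was known for loop-erased walk. The radial case is due to Yadin and Yehudayoff [YY], and the chordal case to Uchiyama [U], who removed a boundary assumption of Suzuki. Berestycki, Laslier and Ray [BLR] treat wired trees and their winding under an additional uniform crossing estimate. Holden [H, §1.3] lists quenched SLE₈ convergence for wired trees on tree-weighted maps as a future direction; that particular setting is not treated here.

To my knowledge, Theorem 2 is new on percolation clusters, and for arbitrary Jordan domains it is new even on $\mathbb Z^2$.

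**Duality.** Bertacco, Gwynne and Sheffield [BGS] prove convergence of Smith embeddings assuming invariance principles for both a map and its dual. Their Remark 1.3 asks whether one implies the other. Theorem 1 with $U=\mathbb C\setminus\{0\}$ shows that it does. They interpolate walks linearly, which is equivalent to our convention when edge diameters tend to zero locally.

Convergence of conjugates was also known for orthodiagonal maps [BP], and for Tutte embeddings whose Maxwell–Cremona potentials converge to a uniformly convex function [BCLR].

### 1.3 Method

The starting point is Uchiyama's boundary estimate [U]. In the intrinsic (conformal) coordinate of an arbitrary domain, a conditioned walk leaves a boundary neighbourhood through the interior and does not creep along the boundary. The mechanism, which goes back to [YY], is that the maximum principle produces paths that planarity forces other paths to cross.

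The Peano curve creates rough *reflecting* boundaries, so we need such an estimate for reflected walks. Hypothesis (IP) says nothing directly about them. We therefore cross the maximum-principle paths with level lines of test functions, as in the length–area method (compare [GJN]). This requires control of both primal and dual energies, which we derive from (IP) in Sections 3 and 4.

Section 5 proves the boundary estimate. Sections 6 and 7 deduce Theorem 2, using the observable of [LSW] and Schramm's quasi-loop argument [S].

### 1.4 Notation

Write
$$\Delta f(x)=\sum_{e=xy}c_e(f(y)-f(x)),\qquad \mathcal E(f;E)=\sum_{e\in E}c_e\,df(e)^2 .$$
We omit $E$ when summing over all edges, and write $\mathcal E^*$ for the dual energy. The energy measure $\Gamma(f)$ puts mass $\frac12\sum_{e=xy}c_e\,df(e)^2$ at $x$. Expanding squares gives
$$\mathcal E(\chi w)=-\sum_x\chi^2w\,\Delta w+\sum_{e=xy}c_e\,w(x)w(y)\,d\chi(e)^2.\tag{2}$$

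The graphs $G,G^*$ and the rungs cut the sphere into small triangles, called *flags*. The *cell* of a primal or dual vertex is the union of the closed flags containing it.

We use the maximum principle in this form. If $h$ is harmonic on a proper set of vertices containing $x$, there is a path from $x$ to the complement of that set along which $h\ge h(x)$. There is also one along which $h\le h(x)$.

## 2. Interior estimates

This section follows ideas of [YY, U].

**Lemma 4.** *Assume (IP).*

*(a) The diameters of cells tend to zero locally uniformly in $U$.*

*(b) (IP) holds from every sequence of vertices converging to a point of $U$.*

*(c) Locally bounded sequences of discrete harmonic functions have locally uniformly convergent subsequences, with harmonic limits. For large $n$, nonnegative discrete harmonic functions satisfy Harnack's inequality on compact subsets of a domain, with constants independent of $n$.*

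*(d) Let $O\Subset U$ be smooth and let $u$ be harmonic near $\overline O$. The discrete harmonic functions in $O$ with boundary values $u$ converge uniformly to $u$.*

*Proof.* With positive probability, Brownian motion makes a loop around $B(p,r)$ inside $B(p,2r)$, in a way that is stable under small uniform perturbations. So for large $n$, $G_n$ contains such a circuit. The circuit encloses all faces meeting $B(p,r)$, which proves (a).

Fix $p$ and small $s,\varepsilon>0$. Choose $r\ll s$ so that Brownian motion from $\overline B(p,r)$ stably surrounds $B(p,2r)$ before leaving $B(p,s/2)$, with probability greater than $1-\varepsilon$.

Let $\nu_n$ be the law of the first vertex of $B(p,r)$ visited by the walk from $o_n$, conditioned on such a visit occurring before it leaves a fixed large smooth domain. By (IP) and the Markov property, the walk started from $\nu_n$ converges to Brownian motion started from a law on $\overline B(p,r)$.

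Let $h$ be harmonic in $B(p,s)$ with values in $[0,1]$, and let $x\in B(p,r)$. A surrounding walk meets the maximum-principle path from $x$. Optional stopping gives $\nu_n(h)\ge(1-\varepsilon)h(x)$ for large $n$. The same applies to $1-h$, so
$$|h(x)-\nu_n(h)|\le\varepsilon.\tag{3}$$
Thus the exit laws of $B(p,s)$ from $x$ and from $\nu_n$ are within $\varepsilon$ in total variation. Letting $s,\varepsilon\to0$ proves (b).

Inequality (3) also gives asymptotic equicontinuity, and (b) gives the mean value property of limits. By (b), the surrounding argument applies to the walk from any $y\in B(p,r)$. It gives $h(y)\ge h(x)/2$ for nonnegative harmonic $h$, and chaining proves (c).

Finally, (b) gives convergence of exit laws from $O$ along all sequences $x_n\to x\in\overline O$. This proves (d). ∎

## 3. Rigidity of the energy

Fix a smooth domain $O\Subset U$. Let $Z_n$ be the discrete harmonic function in $O$ with boundary values $z$, so that $Z_n\to z$ uniformly. For smooth $\phi$, put $\phi_n=\phi\circ Z_n$. We write $dz$ for area measure.

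**Proposition 5.** *There are constants $\sigma_n>0$ such that the following vague limits hold.*

*(a) For smooth $\phi$, $\ \sigma_n^{-1}\Gamma(\phi_n)\to|\nabla\phi|^2dz$ in $O$.*

*(b) If $u_n$ is harmonic in an open set $O'\subset O$ and $u_n\to u$ locally uniformly, then $\sigma_n^{-1}\Gamma(u_n-\phi_n)\to|\nabla(u-\phi)|^2dz$ in $O'$.*

*Proof.* Regard $Z_n$ as $\mathbb R^2$-valued, and define measures on the vertices by
$$A_n(x)=\tfrac12\sum_{e=xy}c_e\,dZ_n(e)\otimes dZ_n(e),\qquad m_n=\operatorname{tr}A_n.$$
The function $Z_n$ is harmonic and its increments tend to zero. Taylor's formula therefore gives, uniformly,
$$\Delta\phi_n=A_n:D^2\phi+o(m_n),\qquad \Gamma(\phi_n)=\nabla\phi\cdot A_n\nabla\phi+o(m_n).\tag{4}$$

*Compactness.* By Lemma 4(b) we may assume $o\in O$. Let $q_n$ be the Green function, with $-\Delta q_n=\mathbf 1_{o_n}$ in $O$ and $q_n=0$ outside. Let $1/s_n$ be its maximum on a fixed closed disc in $O\setminus\{o\}$; this is positive for large $n$.

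Harnack's inequality gives $q_n\asymp1/s_n$ on compact subsets of $O\setminus\{o\}$. By superharmonicity, the lower bound also holds near $o$.

For $f$ vanishing outside $O$, reversibility gives $\sum q_n\Delta f=-f(o_n)$. Apply this to $|Z_n|^2$ minus the harmonic function with the same boundary values. Since $\Delta|Z_n|^2=2m_n$, we get $\sum q_nm_n\le C$. Hence $m_n/s_n$ is locally bounded in $O$.

Next take $f=\phi_n$, where $\phi\in C_c^\infty(O)$ equals $1$ near $o$. By (4),
$$1=-\sum q_n\Delta\phi_n\le C\,m_n(F)/s_n$$
for a fixed compact set $F\subset O\setminus\{o\}$. So $A_n/s_n$ is vaguely precompact, and each subsequential limit $A$ is nonzero.

*Identification.* Let $u$ be a harmonic polynomial, and let $u_n$ be given by Lemma 4(d). For $\phi\in C_c^\infty(O)$, reversibility gives $\sum u_n\Delta\phi_n=0$. Hence $\int u\,D^2\phi:dA=0$. In the sense of distributions, summing over $i,j$,
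$$u\,\partial_{ij}A_{ij}+2\,\partial_iu\,\partial_jA_{ij}+\partial_{ij}u\,A_{ij}=0 .$$
Taking $u=1$ shows $\partial_{ij}A_{ij}=0$. Taking $u=x$ and $u=y$ then shows $\partial_jA_{ij}=0$. Taking $u=x^2-y^2$ and $u=xy$ shows $A_{11}=A_{22}$ and $A_{12}=0$. Therefore $A=\lambda I\,dz$ for a constant $\lambda>0$.

Set $\sigma_n=m_n(B_0)/(2\operatorname{area}B_0)$ for a fixed disc $B_0\Subset O$. Then $A_n/\sigma_n\to I\,dz$ along the full sequence, and (4) gives (a).

For (b), put $w_n=u_n-u\circ Z_n$. On compact subsets of $O'$ we have $w_n\to0$ and $|\Delta w_n|\le Cm_n$. By (2) and (a), $\mathcal E(\chi_nw_n)=o(\sigma_n)$ for every $\chi\in C_c^\infty(O')$. So (b) follows from (a). ∎

By (b), the constants obtained from two nested domains $O$ have ratio tending to $1$. One sequence $\sigma_n$ therefore serves for all $O$.

## 4. Proof of Theorem 1

**Lemma 6 (length–area).** *Let $Q$ be a closed Jordan region, $\chi$ a function on vertices, and $v$ a function on dual vertices. Let $S_0,S_1,P_0,P_1\subset Q$ be connected sets such that each $P_i$ meets both $S_0$ and $S_1$. Suppose that:*

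- *$\chi\le0$ at vertices whose cells meet $S_0$, and $\chi\ge1$ at those whose cells meet $S_1$;*
- *each dual edge meeting $P_0$ has an endpoint where $v\le s$;*
- *each dual edge meeting $P_1$ has an endpoint where $v\ge s+\omega$, with $\omega\ge0$.*

*Let $E$ be the set of edges with $d\chi(e)\ne0$ whose duals meet $Q$. Then*
$$\omega^2\le\mathcal E(\chi;E)\,\mathcal E^*(v;E^*).$$
*The same holds with primal and dual exchanged.*

*Proof.* For $t\in(0,1)$, let $E_t\subset E$ consist of the edges with $\chi\le t$ at one end and $\chi>t$ at the other. Within $Q$, their duals form the common boundary of the cells with $\chi\le t$ and those with $\chi>t$. This closed set separates $S_0$ from $S_1$ in $Q$. By the Phragmén–Brouwer property of the disc, so does one of its components.

That component meets $P_0$ and $P_1$, so $\sum_{e\in E_t}|dv(e^*)|\ge\omega$. Integrating in $t$ gives $\omega\le\sum_E|d\chi(e)||dv(e^*)|$. Now apply Cauchy–Schwarz and $c_ec_{e^*}=1$. ∎

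### Proof of Theorem 1(b)

The function $v_n$ defined by (1) is dual harmonic, and
$$\sigma_n\,\mathcal E^*(v_n;E^*)=\sigma_n^{-1}\mathcal E(u_n;E).\tag{5}$$
By Proposition 5, this quantity is bounded when the edges of $E$ stay in a compact subset of $O$.

*Equicontinuity.* Let $Q=\overline B(p,R)\subset O$, and take dual vertices $f_0,f_1\in B(p,r)$ with $v_n(f_0)\le v_n(f_1)$. The maximum principle gives dual paths $P_0,P_1$ from them to $\partial Q$, with $v_n\le v_n(f_0)$ on $P_0$ and $v_n\ge v_n(f_1)$ on $P_1$.

Apply Lemma 6 with $\chi=\phi_n$, where $\phi$ equals $1$ on $B(p,2r)$, vanishes near $\partial Q$, and has Dirichlet integral $O(1/\log(R/r))$. It shows that the $v_n$ are asymptotically equicontinuous. After subtracting constants, let $v$ be a subsequential limit.

*A Lipschitz bound.* Let $Q$ be a rectangle of width $w$ whose central axis is a segment $[z,z']\subset O$ of length $\ell$. Take its long sides as $S_0,S_1$ and its short sides as $P_0,P_1$. Let $\phi$ be affine, equal to $-\tau$ and $1+\tau$ on the long sides.

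In the limit $n\to\infty$, the product of energies in Lemma 6 is at most $(1+2\tau)^2(\ell/w)\int_Q|\nabla u|^2$. Letting $w,\tau\to0$ yields
$$|v(z)-v(z')|\le|z-z'|\,\sup_{[z,z']}|\nabla u|.\tag{6}$$

*Logarithms.* In an annulus $\Subset U$ centred at $p$, let $l_n\to l=\log|z-p|$ be given by Lemma 4(d). The conjugate of $l_n$, normalized as in (1), is multivalued. Its period is $\sigma_n^{-1}\mathcal E(l_n,\phi_n)$, where $\phi$ is $0$ near the inner circle and $1$ near the outer one. By Proposition 5 and polarization, the period tends to $\int\nabla l\cdot\nabla\phi=2\pi$.

In the coordinate $\zeta=\log(z-p)$, any subsequential limit $\theta$ of these conjugates is $1$-Lipschitz on a vertical strip, by (6). It also satisfies $\theta(\zeta+2\pi i)=\theta(\zeta)+2\pi$. Hence
$$\theta(\zeta)-\theta(\zeta')\le|\zeta-\zeta'+2\pi ik|-2\pi k\longrightarrow\operatorname{Im}(\zeta-\zeta')\qquad(k\to\infty).$$
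Exchanging $\zeta$ and $\zeta'$ shows that $\theta=\arg(z-p)+\text{const}$.

*The general case.* Given $z_0\in O$, choose two such annuli containing $z_0$, with centres $p_1,p_2$ not collinear with $z_0$. Choose $a_1,a_2$ so that $u-\sum a_j\log|z-p_j|$ has zero gradient at $z_0$. Applying (6) to the corresponding discrete combination shows that $v-\sum a_j\arg(z-p_j)$ has derivative zero at $z_0$. Thus $u+iv$ satisfies the Cauchy–Riemann equations at every point. ∎

### Proof of Theorem 1(a)

Let $B\Subset U$ be a disc. By part (b) and Lemma 4(d), there are complex dual harmonic functions $\zeta_n\to z$ and $\xi_n\to z^2$, uniformly near $\overline B$.

Let $Y$ be the dual walk stopped on leaving $B$. Then $M=\zeta_n(Y)$ is a bounded martingale with uniformly small jumps. Put
$$V_k=\sum_{j<k}\mathbb E[(M_{j+1}-M_j)^2\mid\mathcal F_j],\qquad S_k=\sum_{j<k}\mathbb E[|M_{j+1}-M_j|^2\mid\mathcal F_j].$$
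We have $\mathbb ES_\infty\le C$. The process $R=M^2-\xi_n(Y)$ satisfies $|R|\le\varepsilon_n\to0$, and $J=R-V$ is a martingale. Moreover,
$$\mathbb E[|R_{k+1}|^2-|R_k|^2\mid\mathcal F_k]\ge\mathbb E[|J_{k+1}-J_k|^2\mid\mathcal F_k]-2\varepsilon_n(S_{k+1}-S_k).$$
Summing gives $\mathbb E|J_\infty-J_0|^2\le\varepsilon_n^2+2C\varepsilon_n$. By Doob's inequality, $\sup_k|V_k|\to0$ in probability.

So the predictable covariance matrix of $M$ is $\frac12S_kI+o(1)$. Run $M$ with the clock $S/2$, and continue it by an independent Brownian motion after it stops. By the martingale functional central limit theorem, it converges to Brownian motion.

This proves the invariance principle up to the exit from any smaller disc, from any convergent starting points. The Markov property lets us concatenate these local statements. ∎

Sections 2 and 3 now apply to $G_n^*$. By (5) and Proposition 5(b), its constants can be taken to be $1/\sigma_n$. **From here on, primal and dual play symmetric roles.**

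## 5. The boundary estimate

Fix $U_0$ and $c$. Statements in this section hold for all large $n$, uniformly over $(D,\Phi)\in\mathcal D_n(U_0,c)$.

Let $\mathsf C(z)=(z-i)/(z+i)$ and $\varphi=\mathsf C\circ\Phi^{-1}:\overline D\to\overline{\mathbb D}$. Distances measured after applying $\varphi$ are called *intrinsic*. For $p\in\overline{\mathbb D}$, put $\mathcal B(p,r)=\varphi^{-1}(B(p,r))$. All intrinsic radii are less than $1/2$. We use two classical facts.

**(D1)** Every continuum $A\subset\overline D$ satisfies $\operatorname{diam}\varphi(A)\le C\sqrt{\operatorname{diam}A}$. This follows from Beurling's estimate; see [U, Lemma 3.1 and Remark 2]. In particular, flags in $\overline D$ have uniformly small intrinsic diameter.

**(D2)** For some $\rho\in(r,\sqrt r)$, the curve $\varphi^{-1}(\partial B(p,\rho)\cap\mathbb D)$ has length at most $C/\sqrt{\log(1/r)}$. This is Wolff's lemma [P, Proposition 2.2].

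**Lemma 7.** *Given $R,\varepsilon>0$, there is $r>0$ such that for every $p$ some function $\chi:G_D\to[0,1]$ equals $1$ on $\mathcal B(p,r)$, vanishes outside $\mathcal B(p,R)$, and has $\mathcal E(\chi)\le\varepsilon\sigma_n$. The same holds on $G_D^*$ with bound $\varepsilon/\sigma_n$.*

*Proof.* Take $S$ small and then $s\ll S$. Apply Proposition 5(a) to finitely many smooth logarithmic cutoffs. For every $q\in U_0$, this gives a function $\chi_0:G_n\to[0,1]$ that equals $1$ on $B(q,2s)$, vanishes outside $B(q,S)$, and has energy at most $\varepsilon\sigma_n$.

Take $r$ so small that the curve $\ell$ in (D2) has length at most $s$, and choose $q\in\ell$. Let $A$ be the component of $\overline D\cap\overline B(q,2S)$ containing $\ell$. Define $\chi=1$ on $\mathcal B(p,\rho)$, $\chi=\chi_0$ on the rest of $A$, and $\chi=0$ elsewhere.

An edge with exactly one endpoint in $\mathcal B(p,\rho)$ meets $\overline\ell$, so $\chi=1$ at both ends. An edge with exactly one endpoint in $A$ leaves $\overline B(q,2S)$, so $\chi_0=0$ at both ends. It follows that $|d\chi|\le|d\chi_0|$ on every edge of $G_D$. By (D1), $\chi$ vanishes outside $\mathcal B(p,\sqrt r+C\sqrt S)$. ∎

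Lemma 6 remains true for $Q=\overline D$, functions on $G_D$ and $G_D^*$, and paths $P_0,P_1$ in $G_D^*$. Here cells are formed only from flags in $\overline D$, and $E$ contains only interior edges. The one change is that a level set may contain halves of dual edges ending on $\alpha$. These are dead ends and can be discarded.

If $h:G_D\to\mathbb R$ is harmonic off $\alpha$, define its conjugate $v$ on $G_D^*$ by (1) on interior edges and by $v=0$ on $\beta$. This is consistent, because a cycle of $G_D^*$ encloses only vertices where $\Delta h=0$.

The next result is the analogue of Uchiyama's estimate for the walk on $G_D$, which reflects at $\beta$.

**Proposition 8.** *Given $R,\varepsilon>0$, there is $r>0$ such that the following hold for all $p\in\overline{\mathbb D}$.*

*(a) Let $A$ be a connected subgraph of $G_D$ that meets $\mathcal B(p,r)$ and leaves $\mathcal B(p,R)$. The walk on $G_D$ started in $\mathcal B(p,r)$ hits $A$ before leaving $\mathcal B(p,R)$ with probability at least $1-\varepsilon$. The same holds on $G_D^*$.*

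*(b) Suppose $p\in\varphi(\beta)$ and $\mathcal B(p,R)\cap\alpha=\emptyset$. If $h:G_D\to[0,1]$ is harmonic off $\alpha$, its conjugate satisfies $|v|\le\varepsilon$ on $\mathcal B(p,r)$.*

*Proof.* In (a), let $h(x)$ be the probability of failure from $x$. In both cases $0\le h\le1$ and $h\Delta h=0$ in $\mathcal B(p,R)$. By (2) and Lemma 7, there is $R'<R/2$ such that $h$ has energy at most $\sigma_n$ on the edges in $\mathcal B(p,R')$.

Apply Lemma 7 again. For small $r$, it gives primal and dual cutoffs $\chi,\chi^*$ that equal $1$ on $\mathcal B(p,2r)$ and vanish outside $\mathcal B(p,R'/2)$. Their energies are at most $\varepsilon^2\sigma_n$ and $\varepsilon^2/\sigma_n$. We use Lemma 6 with $S_1=\mathcal B(p,r)$ and $S_0=\overline D\setminus\mathcal B(p,R')$.

For (a), let $x\in S_1$. The maximum principle gives a path from $x$ to $S_0$ on which $h\ge h(x)$. The subgraph $A$ contains a path from $S_1$ to $S_0$ on which $h=0$. Hence $h(x)^2\le(\varepsilon^2/\sigma_n)\,\sigma_n$.

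For (b), note that $v$ is dual harmonic in $\mathcal B(p,R')\setminus\beta$. By (5), its energy in $\mathcal B(p,R')$ is at most $1/\sigma_n$. If $f\in S_1$ and $v(f)>0$, the maximum principle gives a dual path from $f$ on which $v\ge v(f)$. It cannot meet $\beta$, so it reaches $S_0$. Taking $\beta$ as the second path gives $v(f)^2\le\varepsilon^2$. The case $v(f)<0$ is the same. ∎

By Wilson's algorithm [W], the branch of $T$ from a vertex to $\alpha$ is the loop erasure of the walk on $G_D$ stopped at $\alpha$. The dual statement holds too.

**Lemma 9.** *Given $\varepsilon>0$, there is $\delta>0$ with the following property. For any fixed vertex, let $L$ be the path in $T$ from it to $b$. With probability at least $1-\varepsilon$, any two vertices of $L$ within intrinsic distance $\delta$ bound a subpath of intrinsic diameter at most $\varepsilon$. The same holds for $T^*$.*

*Proof.* We adapt [S, Lemma 3.4]. All distances are intrinsic. Let $X$ be the walk, and put $\lambda=\varepsilon/5$.

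*Step 1: the number of successive displacements of size $\lambda$ before hitting $\alpha$ is tight.* Take $r$ from Proposition 8, with $R=\lambda/8$ and error $1/2$. The boundaries of the faces meeting $\{|\varphi|\le1-r/2\}$ form a connected subgraph. So from any vertex, with probability at least $1/2$, the walk reaches $\{|\varphi|\le1-r/3\}$ before moving distance $R$.

From there, with probability bounded below, $\varphi(X)$ closely follows a straight segment to a point within distance $r$ of the middle of $\varphi(\alpha)$. This follows from Lemma 4(b), conformal invariance of Brownian motion, and compactness of the family of maps $\Phi$. With probability at least $1/2$, the walk then hits $\alpha$ before moving a further $2R$.

Thus from every vertex, absorption occurs within a bounded number of displacements with probability bounded below. The Markov property gives tightness.

*Step 2: approaches to $\alpha$.* By Proposition 8, we can choose $\delta_1<\lambda/4$ so that the following event has probability at least $1-\varepsilon/2$: after first coming within $2\delta_1$ of $\alpha$, the walk is absorbed before moving distance $\lambda/4$. We work on this event, and take $\delta<\delta_1$. Since $\varphi(\alpha)$ lies in a half-circle, this settles all pairs with a vertex on $\alpha$.

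*Step 3: approaches to earlier strands.* Cover $\overline{\mathbb D}$ by finitely many discs $B(p,\lambda/2)$. Fix one, and put $B_1=\mathcal B(p,\lambda)$ and $B_2=\mathcal B(p,2\lambda)$. Call a path *bad* if it has two vertices in $B_1$, within distance $\delta$, and visits a vertex outside $B_2$ between them. It suffices to show that the final loop erasure is unlikely to be bad.

Let $s_j$ be the successive entrance times into $B_1$, and $t_j$ the subsequent times of exit from $B_2$ or absorption. Let $\Lambda_j$ be the loop erasure of $X[0,s_j]$. Consider its maximal subpaths in $B_2$ that meet $B_1$, other than the one containing its endpoint. There are at most $j-1$ of them. Call them *old strands*.

The loop erasure at time $t_j$ has two parts. The first is an initial segment of $\Lambda_j$ that is not visited during $[s_j,t_j]$. The second consists of vertices visited during that interval. No bad pair is created between $t_{j-1}$ and $s_j$.

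So if the loop erasure is bad at $t_j$ but not at $t_{j-1}$, then during $[s_j,t_j]$ the walk comes within $\delta$ of a vertex $y\in B_1$ of an old strand and never hits that strand. Since the walk left $B_2$ after its earlier visit to $y$, Step 2 shows that $y$ is at distance more than $2\delta_1$ from $\alpha$.

At the first such approach to each old strand, apply Proposition 8(a) with radius $\delta_1$ about $y$. The probability of leaving that ball without hitting the strand tends to zero with $\delta$. By Step 1, it suffices to take a union bound over boundedly many indices $j$ and strands. ∎

## 6. The driving function

By reflection, we may assume $\Phi^{-1}(\alpha)\subset(0,\infty)$. Put
$$F(z)=\frac1\pi\log\frac{\sqrt z-1}{\sqrt z+1},\qquad H=\operatorname{Im}F .$$

**Proposition 10.** *Let $(D_n,\Phi_n)\in\mathcal D_n(U_0,c)$. Let $e_n$ be edges of $\alpha$ with $\Phi_n^{-1}(e_n)\to x\in(0,\infty)$, and let $y_n$ be vertices with $\Phi_n^{-1}(y_n)\to z\in\mathbb H$. The probability that the tree path from $y_n$ to $b$ uses $e_n$ tends to $H(z/x)$.*

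*Proof.* By Wilson's algorithm, this probability is $h_n(y_n)$, where $h_n$ is harmonic off $\alpha$, equals $1$ on $\alpha$ between $a$ and $e_n$, and equals $0$ on the rest of $\alpha$.

Pass to a subsequence along which $\Phi_n$ converges locally uniformly to a conformal map, and $h_n$ converges in the coordinate $\Phi_n$ to a harmonic function $h:\mathbb H\to[0,1]$. By Proposition 8(a), $h$ has boundary values $1$ on $(0,x)$ and $0$ on $(x,\infty)$.

By Theorem 1(b) and Proposition 8(b), a further subsequence of the conjugates converges to a conjugate of $h$ with boundary value $0$ on $(-\infty,0)$. Schwarz reflection extends $h$ evenly to a bounded harmonic function on $\mathbb C\setminus[0,\infty)$. Its boundary values identify it as $H(\cdot/x)$. ∎

Since the sequences are arbitrary, the convergence is uniform over $\mathcal D_n(U_0,c)$ and over $(x,z)$ in compact sets.

### The discrete Loewner chain

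For $k<N$, let $D^k$ be the Dobrushin domain bounded by $r_k$, $b$, and the paths in $T$ and $T^*$ between their ends. It is the region filled by the triangles after $r_k$. The first $k$ triangles reveal exactly the edges that are not interior to $D^k$. Conditionally on them, the remaining tree has the Dobrushin law in $D^k$, because the weight is a product over edges.

Put $K_k=\mathbb H\setminus\Phi^{-1}(D^k)$, and let $g_k:\mathbb H\setminus K_k\to\mathbb H$ be conformal with $g_k(z)=z+2t_k/z+O(z^{-2})$. Let $W_k$ be the image of the mark of $r_k$ under $g_k\circ\Phi^{-1}$. Define
$$\Phi^k=\Phi\circ g_k^{-1}(\cdot+W_k),\qquad W^n(t)=W_k\quad(t_k\le t<t_{k+1}).$$

We use the standard estimates [L, §3.4] for a hull $A\subset\overline B(0,\rho)$:
$$|g_A(z)-z|\le3\rho,\qquad \Big|g_A(z)-z-\frac{\operatorname{hcap}A}{z}\Big|\le\frac{C\rho\operatorname{hcap}A}{|z|^2}.\tag{7}$$
The second holds for $|z|\ge2\rho$. Also $\operatorname{hcap}A\le\rho^2$.

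Suppose $K_k\subset B(0,R)$. By (7) and Koebe distortion, $(D^k,\Phi^k)\in\mathcal D_n(U_0,c_R)$ for some $c_R>0$. By (D1), the next triangle lies within $\delta_n=o(1)$ of the origin in the coordinate $\Phi^k$. Hence the increments of $W_k$ and $t_k$ are $o(1)$, and for $|g_k(z)-W_k|\ge2\delta_n$,
$$g_{k+1}(z)-g_k(z)=\frac{2(t_{k+1}-t_k)}{g_k(z)-W_k}\left(1+O\Big(\frac{\delta_n}{|g_k(z)-W_k|}\Big)\right).\tag{8}$$

Put $\lambda=\sqrt{t_k}+\max_{j\le k}|W_j|+\delta_n$. Summing (8) shows that a point with $|z|\ge C\lambda$ moves by at most $\lambda$ and never enters the hull. So, up to the first exit from $B(0,R)$,
$$K_k\subset B\big(0,\,C(\sqrt{t_k}+\max_{j\le k}|W_j|+\delta_n)\big).\tag{9}$$
Taking $R$ large, all these estimates apply until $t_k$ or $|W_k|$ exceeds any given constant.

**Proposition 11.** *$W^n$ converges in law, locally uniformly, to $\sqrt8$ times standard Brownian motion.*

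*Proof.* We follow the martingale method of [LSW]. Fix a small $\varepsilon>0$, and let $m$ be the first index with $t_m\ge\varepsilon^2$ or $|W_m|\ge\varepsilon$. For large $n$, (9) and (7) give $g_m(z)=z+2t_m/z+O(\varepsilon^3)$ for $|z|\ge1/2$.

Apply Proposition 10 to the same event in $D$ and in $D^m$, with $x=1$ and $z\in\{i,4i\}$ in the original coordinate. We obtain
$$H(z)=\mathbb E\,H(\zeta)+o(1),\qquad \zeta=\frac{g_m(z)-W_m}{g_m(1)-W_m}.$$
Here
$$\zeta-z=(z-1)\Big(W_m+W_m^2-2t_m\frac{z+1}z\Big)+O(\varepsilon^3).$$
Since $F'(z)=1/(\pi\sqrt z\,(z-1))$, Taylor expansion gives
$$F(\zeta)-F(z)=\frac1{\pi\sqrt z}\Big(W_m+\frac{z+1}{4z}(W_m^2-8t_m)\Big)+O(\varepsilon^3).$$
The imaginary parts at $z=i$ and $z=4i$ give two independent linear relations. So for large $n$,
$$\mathbb EW_m=O(\varepsilon^3),\qquad \mathbb E[W_m^2-8t_m]=O(\varepsilon^3),\tag{10}$$
with absolute constants.

Restart in $D^m$, and iterate until $t_k$ or $|W_k|$ exceeds a fixed constant. Each block satisfies (10) conditionally on the past. Since $W_m^2+t_m\ge\varepsilon^2$, each has conditional mean duration at least $\varepsilon^2/10$. The expected number of blocks is therefore $O(\varepsilon^{-2})$.

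At the block endpoints, $W^n$ is thus within $O(\varepsilon)$ in mean of a martingale with jumps $O(\varepsilon)$. By (10) and Doob's inequality, the quadratic variation of this martingale is within $O(\varepsilon)$ in mean of $8t$, uniformly in time. The martingale functional central limit theorem finishes the proof. ∎

## 7. Proof of Theorem 2

We use the following known facts [LSW, RS, L]. SLE₈ is generated by a continuous curve $\eta$ that tends to infinity and fills $\overline{\mathbb H}$. Its closed hull at time $t$ is $\eta[0,t]$. Writing $\hat g_t$ and $\hat W$ for its Loewner maps and driving function, $\hat g_t^{-1}$ extends continuously to $\overline{\mathbb H}$, and $\eta(t)=\hat g_t^{-1}(\hat W_t)$.

Let $\tau_z$ be the hitting time of $z$. By Baire's theorem, scaling and the Markov property, the curve covers a new open set in every time interval. Hence the times $\tau_z$, for rational $z\in\mathbb H$, are dense.

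Couple so that $W^n\to\hat W$ almost surely. For $s<t$, let $\hat K_{s,t}\subset\overline{\mathbb H}$ be the compact set of points swallowed by time $t$ by the Loewner flow started at time $s$. It is the closure of $\hat g_s(\mathbb H\cap\eta[0,t]\setminus\eta[0,s])$, so
$$\hat g_s^{-1}(\hat K_{s,t})\subset\eta[s,t].\tag{11}$$

Equation (8) is an Euler scheme for this flow, valid also at real points. Gronwall's inequality gives the following.

> **(E)** Suppose $t_{j_n}\to s$ and $t_{k_n}\to t>s$. Then the hull $g_{j_n}(K_{k_n}\setminus K_{j_n})$ eventually lies in any given neighbourhood of $\hat K_{s,t}$. Outside that neighbourhood, $g_{k_n}\circ g_{j_n}^{-1}\to\hat g_t\circ\hat g_s^{-1}$ uniformly.

For each rational $z\in\mathbb H$, fix rungs $\rho_n$ whose marks have coordinates $z_n\to z$. Let $k_n(z)$ be the index at which the Peano curve crosses $\rho_n$.

**Step 1: $t_{k_n(z)}\to\tau_z$ in probability.**

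By (E), $\liminf t_{k_n(z)}\ge\tau_z$. For the upper bound, let $j\le k_n(z)$ be the first index with $|g_j(z_n)-W_j|\le r$. Since $|\hat g_t(z)-\hat W_t|<r$ for some $t<\tau_z$, (E) gives $\limsup t_j\le\tau_z$. By (9), $K_j\subset B(0,R)$ with high probability, for a large $R$ independent of $r$.

Given $R$ and $\varepsilon$, choose $r$ small and apply Proposition 8(a) in $D^j$ to its two boundary paths. With conditional probability at least $1-2\varepsilon$, the primal and dual branches from the ends of $\rho_n$ reach these paths within $\Phi^j(\{|w|\le\varepsilon\})$.

On this event, the tree paths joining the ends of $\rho_n$ to those of $r_j$ lie in that set. Together with the two rungs, they enclose all triangles between $r_j$ and $\rho_n$. Hence $t_{k_n(z)}-t_j\le\varepsilon^2$, which proves Step 1.

**A joint coupling.** Let $L_n,L_n^*$ be the tree paths from the ends of $\rho_n$ to $b$. For each integer $m\ge1$, consider the least intrinsic distance between the endpoints of a subpath of either path having intrinsic diameter greater than $1/m$. Set it equal to $2$ if there is no such subpath. By Lemma 9, these variables are tight in $(0,2]$.

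Take any subsequence. By Skorokhod's theorem, along a further subsequence we can couple the trees so that, almost surely, $W^n\to\hat W$ and the following hold for all rational $z$:

1. $t_{k_n(z)}\to\tau_z$.
2. If the intrinsic distance between two points of $L_n$, or of $L_n^*$, tends to zero, then so does the intrinsic diameter of the subpath between them.

The rest of the proof is deterministic.

**Step 2: $g_{k_n(z)}^{-1}\to\hat g_{\tau_z}^{-1}$ uniformly on $\overline{\mathbb H}$, in the spherical metric.**

By (E), the convergence holds locally uniformly in $\mathbb H$. Put
$$\Omega_n=\varphi_n(D_n^{k_n(z)}),\qquad \Omega=\mathsf C(\mathbb H\setminus\eta[0,\tau_z]).$$
Every compact subset of $\Omega$ eventually lies in $\Omega_n$. Both $\mathsf C(z)$ and $1=\mathsf C(\infty)$ lie on $\partial\Omega$.

A nondegenerate, locally uniformly convergent sequence of uniformly bounded conformal maps of the disc converges uniformly if the complements of the images are uniformly locally connected [P, Corollary 2.4]. It therefore suffices to prove the following claim.

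*If $\ell_n$ are crosscuts of $\Omega_n$ whose diameters tend to zero, their endpoints are joined by arcs of $\partial\Omega_n$ whose diameters tend to zero.*

Indeed, two nearby points of the complement can then be joined by a segment, with each crosscut along it replaced by such an arc.

To prove the claim, work in the intrinsic coordinate, and pass to a subsequence along which $\ell_n$ converges to a point $q$. The boundary of $\Omega_n$ consists of $L_n$, $L_n^*$ and two rungs, which shrink to $\mathsf C(z)$ and $1$. Property 2 proves the claim if $q\in\{\mathsf C(z),1\}$, or if both endpoints lie on the same tree path.

In the remaining case, $\ell_n$ joins $L_n$ to $L_n^*$. It cuts $\Omega_n$ into a Jordan domain $\Omega_n'$ adjacent to $\rho_n$ and a Jordan domain $\Omega_n''$ adjacent to $b$.

By property 2, neither tree path can return near $\mathsf C(z)$ after passing near $q$. So $\partial\Omega_n''$ stays a positive distance from $\mathsf C(z)$. Since $\rho_n$ lies outside $\overline{\Omega_n''}$, a fixed ball about $\mathsf C(z)$ misses $\Omega_n''$. Likewise, a fixed ball about $1$ misses $\Omega_n'$.

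Join these two balls by a compact path in $\Omega$. For large $n$, a fixed neighbourhood of this path lies in $\Omega_n$, so the path misses $\ell_n$. Yet it joins $\Omega_n'$ to $\Omega_n''$, a contradiction. This proves the claim and Step 2.

**Step 3: convergence of the curves.**

All diameters here are spherical. Given $\varepsilon>0$, choose rational points $z_1,\dots,z_m$ whose hitting times $s_1<\dots<s_m$ cut $\eta$ into pieces of diameter less than $\varepsilon$. Choose $s_m$ so large that $\mathbb H\setminus\eta[0,s_m]$ also has diameter less than $\varepsilon$. Put $s_0=0$.

Cut $\Phi_n^{-1}(\gamma_n)$ at the indices $k_n(z_i)$. By property 1, these occur in the same order for large $n$. By (E), Step 2 and (11), the $i$th discrete piece eventually lies in the $\varepsilon$-neighbourhood of $\eta[s_{i-1},s_i]$. By Step 2, the last piece eventually lies within $2\varepsilon$ of $\infty$.

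Matching corresponding pieces shows that the distance between $\Phi_n^{-1}(\gamma_n)$ and $\eta$ is eventually at most $3\varepsilon$. Thus every subsequence has a further subsequence converging in law to SLE₈. This proves Theorem 2. ∎
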